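\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\py}{\partial_y}
\newcommand{\tW}{\widetilde W}
\newcommand{\tR}{\widetilde R}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Inelastic collisions of solitary water waves\\ of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the collision of two solitary waves for the two-dimensional Euler equations with a free surface, in finite depth and without surface tension. Let $R_1$ be a solitary wave of any amplitude, subject to a nondegeneracy condition which can fail only at isolated points of the classical global branch. We prove that, outside a finite set of speeds, $R_1$ cannot overtake a slower wave $R_2$ elastically when both waves are linearly stable: no solution is asymptotic to the sum of these two waves both as $t\to-\infty$ and as $t\to+\infty$. When $R_2$ is small, there is no exceptional speed and no stability assumption on $R_1$. For strictly stable waves no rate of convergence is required. In the other cases we ask for some exponential rate at $+\infty$.

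The obstruction is a wave travelling against the two solitary waves. Its amplitude is a meromorphic function of the decay rate of $R_2$. If this function were identically zero, momentum and speed would vary in the same direction along the branch through $R_1$, and also in opposite directions. The argument uses neither a small parameter nor an integrable approximation.
\end{abstract}

\section{Introduction}

We consider an ideal irrotational fluid in the domain $-1<z<\eta(t,x)$, with gravity equal to $1$. Let $\phi$ be the velocity potential, $u=\partial_x[\phi(t,x,\eta(t,x))]$ and $U=(\eta,u)$. In the formulation of Zakharov, Craig and Sulem (see \cite{La}), the Euler equations read
\begin{equation}\label{ww}
\partial_tU+\partial_x\cF(U)=0,\qquad
\cF(U)=\Big(q,\ \eta+\frac{u^2}{2}-\frac{(u\eta_x-q_x)^2}{2(1+\eta_x^2)}\Big),
\end{equation}
where $q=K(\eta)u=\int_{-1}^{\eta}\phi_x\,dz$ and $K(\eta)$ is symmetric. A \emph{solution} is a continuous curve in $H^\infty=\bigcap_sH^s(\RR)$ which solves \eqref{ww} and satisfies $\inf_x(1+\eta)>0$. The system is invariant under $(t,x)\to(-t,-x)$ and conserves the energy
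\[
H(U)=\int\cE\,dx=\frac12\int(\eta^2+uq),\qquad \cE=\frac12\eta^2+\frac12\int_{-1}^\eta|\nabla\phi|^2dz .
\]
Set $\langle V,W\rangle=\int(V^\eta W^u+V^uW^\eta)$, where superscripts denote components. Then $H'(U)V=\langle\cF(U),V\rangle$, so $\cF'(U)$ is symmetric for this pairing.

Let $\cc(k)=(\tan k/k)^{1/2}$. A \emph{solitary wave} of speed $c=\cc(\kappa)$, $0<\kappa<\frac\pi2$, is a solution $R(x-ct)$ of \eqref{ww} such that $R=(\eta,u)$ is even and
\[
c<2,\qquad \phi_x<c,\qquad \eta>0,\qquad \eta'<0\text{ on }(0,\infty),\qquad \lim_{y\to+\infty}e^{\kappa y}\eta(y)\in(0,\infty).
\]
These are classical properties of supercritical waves without stagnation \cite{AT,CS,St}. Such waves exist from small amplitude \cite{FH,Be} up to the extreme wave \cite{AT}.

\subsection{Review of the collision problem}

Solitons of the KdV equation come out of a collision with their original shapes and leave nothing behind. For nonintegrable equations one expects a residue. Martel and Merle proved this for the quartic gKdV equation, for very different speeds in \cite{MM1} and for nearly equal speeds in \cite{MM2}, by describing the solution through the collision. Other perturbative results concern general gKdV equations \cite{Mu}, the BBM equation \cite{MMM} and the Schr\"odinger equation \cite{Pe}. In \cite{MM3}, Martel and Merle reached the explicit range $\frac34<c_2/c_1<1$ by another route. They showed that a solution which is a sum of solitons as $t\to+\infty$ has a tail at $x=+\infty$ that a sum of solitons coming from $t=-\infty$ cannot have. They also stated the expectation that inelasticity holds for nonintegrable systems in general.

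Water waves are the physical problem behind these models, and they are among the motivations given in \cite{MM2}. Experiments, formal expansions and computations indicate that collisions of solitary waves are inelastic, with a very small residue even for large waves \cite{WM,ZS,CGHHS}. On the other hand, Wilkening \cite{Wi} computed elastic collisions in a spatially periodic setting.

The rigorous theory that we know of concerns small waves. The KdV approximation holds over the duration of a collision \cite{SW}. Pego and Sun \cite{PS} proved linear asymptotic stability. With strong surface tension, Ming, Rousset and Tzvetkov \cite{MRT} constructed solutions that converge exponentially to a sum of two solitary waves as $t\to+\infty$. We know of no proof of inelasticity for waves of finite amplitude. There the profile is not explicit and no integrable equation is nearby.

\subsection{Main results}

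For a solitary wave $R$ of speed $c$, the linearization of \eqref{ww} in the moving frame is $\partial_tV=LV$, where
\[
\cL=c-\cF'(R),\qquad L=\py\cL .
\]
An \emph{unstable eigenvalue} is an eigenvalue of $L$ on $H^\infty$ with positive real part. There are finitely many of them (Lemma \ref{le:L}). We say that $R$ is
\begin{itemize}
\item \emph{regular} if no nonzero even $Y\in H^\infty$ satisfies both $\cL Y=0$ and $\langle R,Y\rangle=0$;
\item \emph{stable} if it has no unstable eigenvalue;
\item \emph{strictly stable} if, on $e^{-ay}H^\infty$ with $a>0$ small, the only eigenvalue of $L$ with $\re\lambda\ge0$ is $0$, with geometric multiplicity one and algebraic multiplicity two.
\end{itemize}
A strictly stable wave is stable and regular.

Let $R_1,R_2$ be solitary waves with speeds $c_j=\cc(\kappa_j)$, $c_1>c_2$, and let $x_j(t)=c_jt+y_j$. An \emph{outgoing $2$-soliton} is a solution on some interval $[T,\infty)$ such that
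\begin{equation}\label{out}
w(t)=U(t)-R_1(\cdot-x_1(t))-R_2(\cdot-x_2(t))\to0\quad\text{in $H^\infty$ as }t\to+\infty .
\end{equation}
It \emph{converges at rate $\nu$} if $\|w(t)\|_{H^s}=O(e^{-\nu t})$ for all $s$, and \emph{exponentially} if this holds for some $\nu>0$. An \emph{ingoing multi-soliton} converges in the same way, as $t\to-\infty$, to a finite sum of solitary waves. A \emph{pure $2$-soliton} is a solution on $\RR$ which is both outgoing and ingoing, with the same two waves and possibly shifted positions.

\begin{theorem}[Inelastic collisions at arbitrary amplitude]\label{th1}
Let $R_1$ be a regular solitary wave. There is a finite set $Z\subset(1,c_1)$ such that the following holds for every solitary wave $R_2$ with speed $c_2\in(1,c_1)\setminus Z$.
\begin{enumerate}
\item[\rm(i)] If $R_1$ and $R_2$ are strictly stable, they form no pure $2$-soliton.
\item[\rm(ii)] If $R_1$ and $R_2$ are stable, they form no pure $2$-soliton that converges exponentially as $t\to+\infty$.
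\end{enumerate}
Moreover, whether or not $R_1$ is stable,
\begin{enumerate}
\item[\rm(iii)] there is $c_*>1$ such that the conclusion of {\rm(ii)} holds for every small-amplitude wave $R_2$ of \cite{FH,Be} with $1<c_2<c_*$.
\end{enumerate}
\end{theorem}

Theorem \ref{th1} follows from a statement which involves only one direction of time.

\begin{theorem}[Tail of outgoing $2$-solitons]\label{th2}
Let $R_1$ be a regular solitary wave. There is a finite set $Z\subset(1,c_1)$ with the following property. Let $R_2$ have speed $c_2\in(1,c_1)\setminus Z$, let $\sigma=\kappa_2(c_1-c_2)$ and let $0<\nu\le\sigma$. Assume that
\begin{equation}\label{S}
\text{neither $R_1$ nor $R_2$ has an unstable eigenvalue with }\nu\le\re\lambda\le\sigma .
\end{equation}
Then every outgoing $2$-soliton on $[T,\infty)$ converging at rate $\nu$ satisfies
\[
\int e^{\frac45\kappa_2x}\,\cE(t,x)\,dx=+\infty\quad\text{for all }t\ge T .
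\]
It is not an ingoing multi-soliton whose speeds are all at least $c_2$.
\end{theorem}

\noindent\emph{Comments on the results.}

\smallskip
1. Analytic global bifurcation theory \cite{BT,CWW} gives a curve of solitary waves which starts at small amplitude and approaches stagnation. Along it, the linearized steady problem is invertible on even functions except at isolated points. All the other waves of this curve are regular.

\smallskip
2. Small waves are strictly stable \cite{PS}. According to the computations of Tanaka \cite{Ta}, stability persists up to the first maximum of the energy, at a height of about $0.78$. This has not been proved, and some steeper waves are unstable \cite{Li}. Part (iii) of Theorem \ref{th1} needs no such information on the large wave. Theorem \ref{th2} also applies to two unstable waves. For $\nu=\sigma$, the decay rate of their overlap, condition \eqref{S} only excludes eigenvalues with real part exactly $\sigma$.

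\smallskip
3. No smallness or uniform bound is assumed during the collision. We do not construct multi-solitons. The theorems say that a solution issued from the two waves either loses smoothness or fails to return to them. We do not estimate the defect, we do not treat head-on collisions, and we do not know whether $Z$ is always empty.

\subsection{Strategy of the proofs}

The general plan, a comparison of tails at $x=+\infty$, is that of \cite{MM3}. It has three steps here.

\smallskip
(1) For large time, the tail $e^{-\kappa_2(x-x_2(t))}$ of the slow wave crosses the fast one. Part of it is converted into a linear wave moving to the left, with a coefficient $\rho(\kappa_2)$ that depends only on $R_1$ and $\kappa_2$. We show that $\rho$ is meromorphic near $[0,\kappa_1]$ and is not identically zero. This is the main new point. At both ends of the interval, $\rho$ is governed by the variations $\delta P$ and $\delta c$ of the momentum and of the speed of $R_1$. If $\rho\equiv0$, one end gives $\delta P\,\delta c<0$ and the other gives $\delta P\,\delta c>0$.

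\smallskip
(2) A bound on the energy flux gives an almost monotonicity property, of the kind that Martel and Merle derive from the identity of Kato (see \cite{MM2,MM3}). It shows that ingoing multi-solitons decay on the right, and that this decay persists.

\smallskip
(3) Resolvent estimates in exponentially weighted spaces, a setting taken from \cite{PW,PS}, give the leading term of $w$. The spatial Laplace transform of $w$ then has a pole with residue proportional to $\rho(\kappa_2)$, in a region where it is holomorphic by (2).

\smallskip
Section 2 carries out (1), Section 3 states the decay results, and Sections 4 and 5 carry out (3). The appendices contain the linear estimates and the monotonicity and modulation arguments.

\section{Construction of the interaction profile}

Let $\cH_a$ be the space of pairs $V$ such that $\|V\|_{s,a}=\|e^{ay}V\|_{H^s}$ is finite for all $s$. H\"older's inequality and integration by parts give, for integers $s\geq 0$ and $0\le\theta\le1$,
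\begin{equation}\label{interp}
\|V\|_{s,\theta b}\le C\|V\|_{s,b}^\theta\|V\|_{s,0}^{1-\theta},\qquad
\|V\|_{s,b/2}^2\le C\|V\|_{0,b}\|V\|_{2s,0}.
\end{equation}
Let $K_0=K(0)$, the multiplier with symbol $\tanh\xi/\xi$. We write
\[
\cF(U)=AU+F(U),\qquad A=\begin{pmatrix}0&K_0\\1&0\end{pmatrix},\qquad L_0=\py(c-A).
\]
On multiples of $e^{\pm ky}$, $A$ acts as the matrix $A(k)$ obtained by replacing $K_0$ with $\cc(k)^2$. The quadratic part of $F$ is
\begin{equation}\label{quad}
\Big(\eta u+K_0\py(\eta\,\py K_0u),\ \tfrac12u^2-\tfrac12(\py K_0u)^2\Big).
\end{equation}
The next two lemmas are proved in Appendix A.

\begin{lemma}[Weighted estimates]\label{le:W}
Let $U$ vary in a bounded subset of $H^\infty$ on which $1+\eta$ has a positive lower bound. Let $1\le n\le3$, and suppose that the sum of every subfamily of $a_1,\dots,a_n$ lies in $(-\frac\pi2,\frac\pi2)$. Then, for $s\ge1$,
\[
\|\cF^{(n)}(U)[V_1,\dots,V_n]\|_{s,a_1+\dots+a_n}\le C\prod_i\|V_i\|_{s+2,a_i}.
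\]
\end{lemma}

We refer to this as using the \emph{weights} $(a_1,\dots,a_n)$. The operators agree on intersections of the spaces $\cH_a$. They therefore extend to sums of these spaces, for instance to $e^{-ky}\in\cH_{k-\varepsilon}+\cH_{k+\varepsilon}$.

Fix a solitary wave $R$ of speed $c=\cc(\kappa)$. Bernoulli's law gives $(c-u)^2=(c^2-2\eta)(1+\eta'^2)$, so $R\in\cH_b$ for $|b|<\kappa$. Since $F'(R)V=\int_0^1F''(tR)[R,V]\,dt$,
\begin{equation}\label{loc}
F'(R):\cH_a\to\cH_b\qquad\text{if }|a|,|b|<\tfrac\pi2\text{ and }|a-b|<\kappa .
\end{equation}
We have $R=(c-A)^{-1}F(R)$, and $F(R)\in\cH_b$ for $|b|<\min(2\kappa,\frac\pi2)$. In a strip slightly wider than $|\mathrm{Im}\,\xi|\le\kappa$, the only singularities of the symbol of $(c-A)^{-1}$ are simple poles at $\pm i\kappa$. Shifting the contour, we find $\tau>0$ such that
\begin{equation}\label{tail}
R-\tau e^{\mp\kappa y}(c,1)\in\cH_{\pm b}\qquad\text{for $b>\kappa$ close to }\kappa .
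\end{equation}

\begin{lemma}[Linearized operator]\label{le:L}
There is $a_0\in(0,\kappa/4)$ such that the following holds for $0\le a\le a_0$, with some $\mu_a\ge0$ which is positive if $a>0$.
\begin{enumerate}
\item[\rm(i)] On $\cH_a$, the resolvent $(\lambda-L)^{-1}$ is meromorphic in $\re\lambda>-\mu_a$. In each closed half-plane contained in this region it has finitely many poles. Away from them it is uniformly bounded from $\|\cdot\|_{1,a}$ to $\|\cdot\|_{-1,a}$.
\item[\rm(ii)] For $\re\lambda>0$, the operators $(\lambda-L_0)^{-1}$ on these spaces agree on intersections. The poles of $(\lambda-L)^{-1}$ with $\re\lambda>0$ are the unstable eigenvalues, and they are finite in number.
\item[\rm(iii)] If $R$ is strictly stable, $a>0$ is small and $\Pi$ is the spectral projection at $0$, then $\|e^{tL}(1-\Pi)V\|_{4,a}\le Ce^{-\mu t}\|V\|_{6,a}$ for some $\mu>0$ and all $t\ge0$.
\item[\rm(iv)] Every odd $Y\in\cH_0$ with $\cL Y=0$ is a multiple of $R'$.
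\end{enumerate}
By the reflection $y\to-y$, {\rm(i)--(iii)} also hold for $-L$ and $-L_0$ on $\cH_{-a}$.
\end{lemma}

For $0<k<\kappa$, set
\[
E_k=e^{-ky}(\cc(k),1),\qquad\sigma(k)=k(c-\cc(k)),
\]
so that $(\sigma+L_0)E_k=0$. Except for finitely many $k$, the number $\sigma(k)$ is not an unstable eigenvalue. There is then a unique $\tW_k\in\cH_0$ such that
\begin{equation}\label{profile}
(\sigma+L)\tW_k=\py F'(R)E_k ,\qquad\text{that is,}\qquad(\sigma+L)W_k=0\quad\text{for }W_k=E_k+\tW_k .
\end{equation}
Define $\gamma=\gamma(k)\in(0,\frac\pi2)$ and $\nn$ by
\begin{equation}\label{gamma}
\gamma\,(c+\cc(\gamma))=\sigma(k),\qquad\nn(\gamma)=(1,-\cc(\gamma)).
\end{equation}
Then $\nn(\gamma)A(\gamma)=-\cc(\gamma)\nn(\gamma)$. Since $c<2$, we have $\gamma<k\frac{c-1}{c+1}<\frac k3$. The \emph{reflection coefficient} is
\begin{equation}\label{rho}
\rho(k)=\int e^{\gamma y}\,\nn(\gamma)\cdot F'(R)W_k\,dy .
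\end{equation}

\begin{proposition}\label{pr:rho}
If $R$ is regular, then $\rho$ has finitely many zeros in $(0,\kappa)$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Meromorphic continuation}

The functions $\sigma$ and $\gamma$ are holomorphic near $[0,\kappa]$ and vanish at both ends. We show that $\rho$ extends meromorphically to a neighborhood of this closed interval.

Let $k_0\in[0,\kappa)$ and $0<a<\min(a_0,\kappa-k_0)$. By \eqref{loc}, $F'(R)E_k$ is a holomorphic function of $k$ near $k_0$ with values in $\cH_{-a}$. By Lemma \ref{le:L}, \eqref{profile} has a solution $Y_k\in\cH_{-a}$ which is meromorphic near $k_0$. For real $k>0$ we have
\begin{equation}\label{flat}
\tW_k=(\sigma+L_0)^{-1}\py F'(R)W_k ,
\end{equation}
and $F'(R)W_k\in\cH_0\cap\cH_{-a}$. Hence $\tW_k\in\cH_{-a}$ and $\tW_k=Y_k$. By \eqref{loc}, $\rho$ is meromorphic near $k_0$. In this case we put $E_k^*=E_k$.

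Now let $k_0=\kappa$, $\epsilon=\kappa-k$ and $h=\kappa\,\cc'(\kappa)>0$. Then
\begin{equation}\label{ratios}
\frac\sigma\epsilon\to h,\qquad\frac\gamma\epsilon\to\frac h{c+1}\qquad\text{as }\epsilon\to0 .
\end{equation}
Define $\mathbf f(k)$ by $F''(0)[e^{\kappa y}(c,1),E_k]=e^{\epsilon y}\mathbf f(k)$. By \eqref{quad}, and by differentiating $k\,\cc(k)^2=\tan k$,
\begin{equation}\label{f}
\mathbf f(\kappa)=(2c,\ 1+\tan^2\kappa)=(2c,\ c^2+2ch).
\end{equation}
Fix $a>0$ small. We write $F'(R)E_k$ as $F''(0)[R,E_k]$ plus an integral of $F'''[R,R,E_k]$, and we use \eqref{tail} and Lemma \ref{le:W}. This shows that
\begin{equation}\label{cross}
F'(R)E_k-\tau e^{\epsilon y}\mathbf f(k)\quad\text{is holomorphic near $\kappa$ with values in }\cH_{-a}.
\end{equation}
The vector $\mathbf g=(c+\sigma/\epsilon-A(\epsilon))^{-1}\mathbf f$ is holomorphic near $\kappa$, because $(c+h)^2>1$. It satisfies $(\sigma+L_0)(e^{\epsilon y}\mathbf g)=\py(e^{\epsilon y}\mathbf f)$. Put $E_k^*=E_k+\tau e^{\epsilon y}\mathbf g$. For $0<\epsilon<a$, \eqref{flat} and \eqref{cross} show that $Y_k=W_k-E_k^*$ belongs to $\cH_{-a}$. It solves
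\[
(\sigma+L)Y_k=\py\big(F'(R)E_k^*-\tau e^{\epsilon y}\mathbf f\big),
\]
whose right side is holomorphic in $\cH_{-a}$. So $Y_k$ extends meromorphically near $\kappa$. Splitting the integrals at $y=0$, and using \eqref{tail} and \eqref{cross} for $y<0$, we find that
\begin{equation}\label{poles}
\langle R,E_k^*\rangle-\frac{\tau\,(c+\cc(k))}{\epsilon}\qquad\text{and}\qquad
\int e^{\gamma y}\nn\cdot F'(R)E_k^*-\frac{\tau\,\nn\cdot\mathbf f}{\epsilon+\gamma}
\end{equation}
are holomorphic near $\kappa$. Thus $\rho$ is meromorphic near $\kappa$ as well.

It remains to prove that $\rho\not\equiv0$.

\subsection{Integral identities}

Set $M=\int\eta$, $\Gamma=\int u$ and $P=\int\eta u$. The following relations go back to the classical work on solitary waves, see \cite{LH}.

\begin{lemma}\label{le:int}
We have $M>0$, $P>0$, $\Gamma=cM-P$ and $(c^2-1)M\le\frac32cP$.
\end{lemma}

\begin{proof}
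Since $q=c\eta$, we have $cP=\int uq=\iint|\nabla\phi|^2>0$. The uniform flow gives $K(\eta)1=1+\eta$. By symmetry of $K(\eta)$, $cM=\int q=\Gamma+P$. Next, we integrate the second component of $\cF(R)=cR$ and apply Cauchy's theorem to $(\phi_x-i\phi_z)^2$. This gives
\[
(c^2-1)M-cP=c\Gamma-M=\int F^u(R)=\frac12\int\phi_x(y,-1)^2\,dy .
\]
The fluid contains the strip $-1<z<0$. There, the Fourier transform of $\phi_x$ is $\cosh(\xi(z+1))$ times its value at the bottom. Hence the last expression is at most $\frac12\iint|\nabla\phi|^2=\frac12cP$.
\end{proof}

Two symmetries give explicit solutions of the linearized steady equation. Let
\[
\mathbf e=(0,1),\qquad\Lambda=\big(1+\eta-y\eta',\ \tfrac12u-yu'\big).
\]
The identity $K(\eta)1=1+\eta$ gives $\cF'(R)\mathbf e=(1+\eta,u)$. The dilated waves $R_l=(l-1+l\eta(y/l),\sqrt l\,u(y/l))$ satisfy $\cF(R_l)=c\sqrt l\,R_l+(l-1)(-c\sqrt l,1)$. Differentiating at $l=1$, we obtain
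\begin{equation}\label{sym}
\cL\mathbf e=(-1,c)-R,\qquad\cL\Lambda=(c,-1)-\tfrac c2R .
\end{equation}
We also have
\begin{equation}\label{sym2}
\langle R,\mathbf e\rangle=M,\qquad\langle R,\Lambda\rangle=\Gamma+\tfrac52P,\qquad\int\big(\Lambda-(1,0)\big)=\big(2M,\tfrac32\Gamma\big).
\end{equation}

We call a real pair $(Y,\delta c)\in\cH_{-a}\times\RR$, with $0<a\le a_0$, a \emph{variation} of $R$ if $\py(\cL Y+\delta c\,R)=0$. No nonzero constant lies in $\cH_{-a}$, so that
\begin{equation}\label{var}
\cL Y=-\delta c\,R,\qquad\text{that is,}\qquad(c-A)Y=F'(R)Y-\delta c\,R .
\end{equation}
By \eqref{loc}, $Y$ decays exponentially at both ends. We set $\delta P=\langle R,Y\rangle$ and $\delta\ell=\int(Y^\eta-Y^u)$.

\begin{lemma}\label{le:var}
\begin{enumerate}
\item[\rm(i)] Every variation satisfies
\begin{equation}\label{dl}
(c+1)\,\delta\ell=\big(1-\tfrac c2\big)\delta P+\big((c-1)M+\tfrac32P\big)\delta c .
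\end{equation}
\item[\rm(ii)] The product $\delta P\,\delta c$ cannot be positive for one variation and negative for another.
\item[\rm(iii)] If $R$ is regular and $\delta P=\delta c=0$, then $Y$ is a multiple of $R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pairing \eqref{var} with $\mathbf e$ and with $\Lambda$ gives
\[
\int(cY^\eta-Y^u)-\delta P=-M\,\delta c,\qquad
\int(cY^u-Y^\eta)-\tfrac c2\delta P=-\big(\Gamma+\tfrac52P\big)\delta c .
\]
Subtracting and using $\Gamma=cM-P$, we get (i). For two variations, the symmetry of $\cL$ gives $\delta P_1\,\delta c_2=\delta P_2\,\delta c_1$. Hence $(\delta P_1\delta c_1)(\delta P_2\delta c_2)$ is a square, which proves (ii). In (iii), the even part of $Y$ vanishes by regularity, and Lemma \ref{le:L}(iv) applies to the odd part.
\end{proof}

\subsection{Behavior at the two endpoints}

Assume for contradiction that $\rho\equiv0$. Near either endpoint, write $Y_k=\beta_kR'+Y_k^\perp$ with $\int Y_k^\perp\cdot R'=0$. Set $d_k=\sigma\beta_k$ and $W_k^\perp=E_k^*+Y_k^\perp$. Since $LR'=0$,
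\begin{equation}\label{Wperp}
\sigma W_k^\perp+\py(\cL W_k^\perp+d_kR)=0 .
\end{equation}
We claim that
\begin{equation}\label{IJ}
\langle R,W_k^\perp\rangle=0,\qquad\int e^{\gamma y}\nn\cdot\big(F'(R)W_k^\perp-d_kR\big)=0 .
\end{equation}
The first identity follows by pairing \eqref{Wperp} with $R$, since $\cL R'=0$ and $\langle R,R'\rangle=0$. For the second, $F'(R)R'=\py F(R)=\py(c-A)R$ and \eqref{gamma} give
\[
\int e^{\gamma y}\nn\cdot F'(R)R'=-\sigma\int e^{\gamma y}\nn\cdot R .
\]
So the integral in \eqref{IJ} equals $\rho(k)$.

\medskip
\emph{The endpoint $k=\kappa$.} We multiply the triple $(1/\epsilon,Y_k^\perp,d_k)$ by the power of $\epsilon$ that makes it holomorphic and nonzero at $\epsilon=0$. Let $(\theta,Y,\delta c)$ be its value there. We multiply \eqref{Wperp} and \eqref{IJ} by the same power. This power tends to $0$, so $E_k^*$ drops out of the equation, and $(Y,\delta c)$ is a variation. The two poles in \eqref{poles} survive. By \eqref{ratios}, \eqref{f} and \eqref{var}, the limits of \eqref{IJ} are
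\[
2c\,\tau\theta+\delta P=0,\qquad
\frac{c+1}{c+1+h}\,2c\,\tau\theta\,\Big(1-\frac c2-h\Big)+(c+1)\,\delta\ell=0 .
\]
Eliminating $\theta$ and using \eqref{dl}, we find
\begin{equation}\label{endA}
\big((c-1)M+\tfrac32P\big)\,\delta c=-\frac{h\,(2+c/2)}{c+1+h}\,\delta P .
\end{equation}
If $\delta P=\delta c=0$, then $\theta=0$. Also $Y=0$, by Lemma \ref{le:var}(iii) and $\int Y\cdot R'=0$. This contradicts the normalization. Hence this variation has $\delta P\,\delta c<0$.

\medskip
\emph{The endpoint $k=0$.} We multiply $(1,Y_k^\perp,d_k)$ by the power of $k$ that makes it holomorphic and nonzero at $0$, with value $(\theta,Y,d)$. Let $W=\theta(1,1)+Y$. By \eqref{Wperp}, $\cL W+dR$ is constant. Letting $y\to-\infty$ identifies the constant as $\theta(c-1)(1,1)$. Thus $F'(R)W-dR=(c-A)Y$, and $Y$ decays exponentially at both ends. The identities \eqref{IJ} become
\[
\langle R,W\rangle=0,\qquad\int(Y^\eta-Y^u)=0 .
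\]
By \eqref{sym}, the pair
\[
Y_*=W-\theta(\Lambda+\mathbf e),\qquad\delta c=d-\theta\big(1+\tfrac c2\big)
\]
is a variation. By \eqref{sym2} and $\Gamma=cM-P$, it has
\[
\delta P=-\theta\big((c+1)M+\tfrac32P\big),\qquad\delta\ell=-\theta\big((2-\tfrac32c)M+\tfrac32P\big).
\]
Inserting this in \eqref{dl}, we find
\begin{equation}\label{endB}
\big((c-1)M+\tfrac32P\big)\,\delta c=-\theta\big(\tfrac94cP-(c^2-1)M\big).
\end{equation}
The last bracket is positive by Lemma \ref{le:int}. If $\theta=0$, then $\delta P=\delta c=0$, and as before $Y=0$ and $d=0$, which is excluded. Hence this variation has $\delta P\,\delta c>0$.

\medskip
The two conclusions contradict Lemma \ref{le:var}(ii). So $\rho\not\equiv0$, and Proposition \ref{pr:rho} is proved. \qed

\section{Preliminary decay arguments}

We return to two waves $R_1,R_2$. Set
\[
\tR_j(t,x)=R_j(x-x_j(t)),\qquad D(t)=x_1(t)-x_2(t),\qquad\alpha=\tfrac45\kappa_2,\qquad a_1=\tfrac38\kappa_2 .
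\]
Let $L_j$ be the linearized operator at $R_j$, and take $a_0$ suitable for both waves. We write $\cH_a^{(j)}$ for the space $\cH_a$ in the variable $y=x-x_j(t)$. The next two propositions are proved in Appendix B.

\begin{proposition}[Decay in space]\label{pr:space}
\begin{enumerate}
\item[\rm(i)] If $U$ is an ingoing multi-soliton on $(-\infty,T]$ whose speeds are all at least $c_2$, then $\sup_{t\le T}\int e^{\alpha(x-c_2t)}\cE\,dx<\infty$.
\item[\rm(ii)] If $U$ is an outgoing $2$-soliton on $[T,\infty)$ and
\begin{equation}\label{hyp}
\int e^{\alpha x}\cE(T,x)\,dx<\infty ,
\end{equation}
then $w$ is bounded in $\cH_b^{(1)}$ and in $\cH_{-b}^{(2)}$ on $[T,\infty)$, for $0\le b\le a_1$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Decay in time]\label{pr:time}
If $R_1$ and $R_2$ are strictly stable, every outgoing $2$-soliton satisfying \eqref{hyp} converges exponentially.
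\end{proposition}

We say that a function has \emph{order $m$} in $\cH_a^{(j)}$ if all its norms in this space are $O(e^{-m'D(t)})$ as $t\to+\infty$, for every $m'<m$.

\begin{lemma}\label{le:PW}
Let $0\le a\le a_0$ and $0<m<m'$. Suppose that $\partial_tv=L_jv+g$ in the frame of $R_j$, where $v$ has order $m$ and $g$ has order $m'$ in $\cH_{-a}^{(j)}$. If $R_j$ has no unstable eigenvalue with $m\le\re\lambda/(c_1-c_2)\le m'$, then $v$ has order $m'$.
\end{lemma}

\begin{proof}
After a cutoff in time, $v$ and $g$ vanish for $t\le T$. Their Laplace transforms in $t$ satisfy $\hat v(\lambda)=(\lambda-L_j)^{-1}\hat g(\lambda)$ on a line where $-\re\lambda/(c_1-c_2)$ is slightly less than $m$. By Lemma \ref{le:L}, the resolvent is holomorphic and bounded between this line and $-\re\lambda=m'(c_1-c_2)$. By the Paley--Wiener theorem, $e^{m''D}\|v\|_{-1,-a}\in L^2(dt)$ for all $m''<m'$. Since all norms of $v$ are bounded, interpolation gives the same for $\|v\|_{s,-a}$. The equation then gives it for $\partial_tv$, and Sobolev's inequality in $t$ concludes.
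\end{proof}

\section{Asymptotics of outgoing $2$-solitons}

Let $G=F(U)-F(\tR_1)-F(\tR_2)$, so that
\begin{equation}\label{eqw}
\partial_tw+\partial_x(Aw+G)=0 .
\end{equation}
Let $E$, $\tW$, $W$ be the functions of Section 2 for $R=R_1$ and $k=\kappa_2$, so that $\sigma(k)=\sigma$. Let $\tau_2$ be the constant in \eqref{tail} for $R_2$.

\begin{proposition}\label{pr:asy}
Let $U$ be an outgoing $2$-soliton converging at a rate $\nu\in(0,\sigma]$, and assume \eqref{S} and \eqref{hyp}. Then $w$ has order $\kappa_2$ in $\cH_0$. For $0<b<a_1$, the function
\[
G-\tau_2e^{-\kappa_2D}F'(R_1)W
\]
has an order strictly larger than $\kappa_2$ in $\cH_b^{(1)}$.
\end{proposition}

\begin{proof}
Condition \eqref{S} ensures that $\tW$ is defined. We write
\[
G=F'(\tR_1)w+F'(\tR_2)w+S+N_1+N_2,\qquad S=F(\tR_1+\tR_2)-F(\tR_1)-F(\tR_2).
\]
By Taylor's formula, $S$, $N_1$ and $N_2$ are integrals of terms of the respective forms
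\[
F''[\tR_1,\tR_2],\qquad F''[w,w],\qquad F'''[\tR_1,\tR_2,w].
\]
Similarly, $S-F'(\tR_1)\tR_2$ is an integral of terms $F'''[\tR_1,\tR_2,\tR_2]$. For large $t$, the base points stay in a set to which Lemma \ref{le:W} applies.

We use three facts. The wave $\tR_1$ has order $b$ in $\cH_{-b}^{(2)}$ for $0\le b<\kappa_1$. The wave $\tR_2$ has order $b$ in $\cH_b^{(1)}$ for $0\le b<\kappa_2$. By \eqref{interp} and Proposition \ref{pr:space}(ii), if $w$ has order $m$ in $\cH_0$, then
\begin{equation}\label{ord}
w\text{ has order }m(1-b/a_1)\text{ in }\cH_b^{(1)}\text{ and in }\cH_{-b}^{(2)},\qquad0\le b\le a_1 .
\end{equation}
Let $m_0=\nu/(c_1-c_2)$. Since the unstable eigenvalues are finite in number, there is $\varepsilon>0$ such that none of them has $\re\lambda/(c_1-c_2)\in[m_0-\varepsilon,\kappa_2+\varepsilon]$. Fix $a>0$ small compared with $\varepsilon$, $m_0$, $a_0$ and $\kappa_1-\kappa_2$, and such that \eqref{tail} holds for $R_2$ with $b=\kappa_2+a$. Suppose that $w$ has order $m\in[m_0,\kappa_2]$ in $\cH_0$. This holds for $m=m_0$.

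\smallskip
\emph{Step 1. Near the slow wave.} In the frame of $R_2$,
\[
\partial_tw=L_2w-\py\big(F'(\tR_1)w+S+N_1+N_2\big).
\]
We estimate the source in $\cH_{-a}^{(2)}$. With the weights $(-a,0)$ and $(-a,0,0)$, the terms $F'(\tR_1)w$ and $N_2$ have order $m+a$. With $(-a,0)$, $N_1$ has order $m(2-a/a_1)\ge m+a$. With $(-b,b-a)$ and $b\uparrow\kappa_2+a$, $S$ has order $\kappa_2+a$. By \eqref{ord} and Lemma \ref{le:PW}, $w$ has order $m+a$ in $\cH_{-a}^{(2)}$.

\smallskip
\emph{Step 2. Global estimate.} In the frame of $R_1$,
\begin{equation}\label{front}
\partial_tw=L_1w-\py\big(F'(\tR_2)w+S+N_1+N_2\big).
\end{equation}
We estimate the source in $\cH_0$. By Step 1 and the weights $(a,-a)$, $F'(\tR_2)w$ has order $m+a$. So do $N_1$ and, with the weights $(-a,a,0)$, $N_2$. With $(-b,b)$ and $b\uparrow\kappa_2$, $S$ has order $\kappa_2$. By Lemma \ref{le:PW}, $w$ has order $\min(m+a,\kappa_2)$.

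After finitely many repetitions of Steps 1 and 2, $w$ has order $\kappa_2$. Then $F'(\tR_2)w$, $N_1$ and $N_2$ have order $\kappa_2+a$ in $\cH_0$.

\smallskip
\emph{Step 3. The leading term.} Let $b'=\kappa_2+a$ and $0\le b<a_1$. By \eqref{tail}, $\tR_2-\tau_2e^{-\kappa_2D}E$ has order $b'$ in $\cH_{b'}^{(1)}$. We use the weights $(b-b',b')$ for its contribution to $F'(\tR_1)\tR_2$, and $(b-b',b'/2,b'/2)$ for $S-F'(\tR_1)\tR_2$. We obtain that
\begin{equation}\label{Sexp}
S-\tau_2e^{-\kappa_2D}F'(R_1)E\quad\text{has order }\kappa_2+a\text{ in }\cH_b^{(1)} .
\end{equation}
The factor $e^{-\kappa_2D}$ is a constant multiple of $e^{-\sigma t}$. By \eqref{profile}, \eqref{front} and \eqref{Sexp} with $b=0$, the function $w_1=w-\tau_2e^{-\kappa_2D}\tW$ solves $\partial_tw_1=L_1w_1+g$, where $g$ has order $\kappa_2+a$ in $\cH_0$. By Lemma \ref{le:PW}, $w_1$ has order $\kappa_2+a$.

\smallskip
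\emph{Step 4. Conclusion.} Let $0<b<a_1$. In $\cH_b^{(1)}$, the term $F'(\tR_1)w_1$ has order $\kappa_2+a$. The terms $F'(\tR_2)w$ and $N_2$ have order $\kappa_2+b$, by putting the weight $b$ on $\tR_2$. By \eqref{ord}, $N_1$ has order $\kappa_2(2-b/a_1)>\kappa_2$. Together with \eqref{Sexp}, this proves the proposition.
\end{proof}

\section{Nonexistence of a pure $2$-soliton}

Let $\rho$ be the reflection coefficient of $R_1$ and let
\[
Z=\{\cc(k):\ 0<k<\kappa_1,\ \rho(k)=0\}.
\]
This set is finite by Proposition \ref{pr:rho}.

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose that the weighted energy is finite at some time, which we rename $T$. Then \eqref{hyp} holds, and we work in the frame of $R_1$. For complex $\zeta$ with $0<\re\zeta<a_1$, set
\[
m(t,\zeta)=\int e^{\zeta y}\,\nn(\zeta)\cdot w\,dy,\qquad
g(t,\zeta)=\int e^{\zeta y}\,\nn(\zeta)\cdot G\,dy,\qquad
\lambda(\zeta)=\zeta\,(c_1+\cc(\zeta)).
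\]
By Proposition \ref{pr:space}(ii), $m$ and $g$ are holomorphic in $\zeta$. Equation \eqref{eqw} gives
\[
\partial_tm=-\lambda(\zeta)m+\zeta g .
\]
By Proposition \ref{pr:asy},
\[
g=\tau_*e^{-\sigma t}g_1(\zeta)+r(t,\zeta),\qquad g_1(\zeta)=\int e^{\zeta y}\,\nn(\zeta)\cdot F'(R_1)W\,dy ,
\]
where $\tau_*>0$. On each compact subset of the strip, $|r|\le Ce^{-(\sigma+\varepsilon)t}$ for some $\varepsilon>0$.

For small real $\zeta>0$, \eqref{ord} shows that $e^{\lambda(\zeta)t}m(t,\zeta)\to0$ as $t\to+\infty$. Integrating from $T$ to $+\infty$, we get
\begin{equation}\label{pole}
\tau_*\,\frac{e^{(\lambda(\zeta)-\sigma)T}}{\sigma-\lambda(\zeta)}\,g_1(\zeta)
=-\frac{e^{\lambda(\zeta)T}m(T,\zeta)}{\zeta}-\int_T^\infty e^{\lambda(\zeta)t}r(t,\zeta)\,dt .
\end{equation}
The function $\lambda$ increases from $0$ to $\sigma$ on $[0,\gamma]$, where $\gamma=\gamma(\kappa_2)<\kappa_2/3<a_1$. So the right side of \eqref{pole} is holomorphic in a neighborhood of $(0,\gamma]$. By analytic continuation, the left side has no pole at $\gamma$. Therefore
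\[
\rho(\kappa_2)=g_1(\gamma)=0,
\]
which contradicts $c_2\notin Z$. The last assertion of the theorem follows from Proposition \ref{pr:space}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
In case (ii), \eqref{S} holds for every $\nu$, and Theorem \ref{th2} applies. In case (i), a pure $2$-soliton satisfies \eqref{hyp} by Proposition \ref{pr:space}(i). It converges exponentially by Proposition \ref{pr:time}, which brings us back to case (ii).

For (iii), we use Theorem 3.2 of \cite{PS}: if $c_2-1$ is small, the spectrum of the linearization at $R_2$ in the energy space is the imaginary axis. Thus $R_2$ is stable. The wave $R_1$ has finitely many unstable eigenvalues, and $\sigma\to0$ as $c_2\to1$. So \eqref{S} holds for every $\nu\in(0,\sigma]$ once $c_2$ is close to $1$. Since $Z$ is finite, we may also assume $c_2\notin Z$, and Theorem \ref{th2} applies.
\end{proof}

\appendix

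\section{Preliminary results on solitary waves}

\subsection{Proof of Lemma \ref{le:W}}

The stream function $\Psi$ is harmonic and vanishes at the bottom. On the surface it satisfies $\Psi_z-\eta_x\Psi_x=u$, and its trace there is $q$. We map the strip $-1<z<0$ onto the fluid by $z\mapsto z+(1+z)\eta$. Then $\Psi$ solves a uniformly elliptic mixed problem in divergence form, whose coefficients are smooth functions of $(z,\eta,\eta_x)$.

The derivatives of $\Psi$ with respect to $U$ solve the same problem. Their data are in divergence form, and are sums of products of the $V_i$ and $\partial_xV_i$ with lower derivatives of $\nabla\Psi$ with respect to $U$. The weights add in these products. It therefore suffices to bound the solution operator in Sobolev spaces with weight $e^{ax}$, $|a|<\frac\pi2$, uniformly in $U$.

Choose $\varepsilon>0$ with $(1+\varepsilon)|a|<\frac\pi2$. Define $\omega(x)$ by $\omega(0)=1$, $\omega'=a\omega$ where $\eta\le\varepsilon$, and $\omega'=0$ elsewhere. The set $\{\eta>\varepsilon\}$ has measure at most $\varepsilon^{-2}\|\eta\|_{L^2}^2$, so $\omega$ is uniformly comparable to $e^{ax}$. In the fluid domain, the Poincar\'e inequality on vertical segments gives
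\[
\iint\nabla\Psi\cdot\nabla(\omega^2\Psi)=\iint\big(|\nabla(\omega\Psi)|^2-\omega'^2\Psi^2\big)\ge\Big(1-\frac{4(1+\varepsilon)^2a^2}{\pi^2}\Big)\iint|\nabla(\omega\Psi)|^2 .
\]
This is the weighted $H^1$ estimate. It also holds for truncated weights, so the solution does not depend on $a$. Local elliptic regularity gives the higher norms. The explicit formula for the second component of $\cF$ completes the proof. \qed

\subsection{Proof of Lemma \ref{le:L}}

\emph{Change of variables.} Let $(v_1,v_2)$ be $\nabla\phi$ on the surface of the solitary wave. In the unknowns $V^\eta$ and $\chi=V^u-\py(v_2V^\eta)$, the linearized system is (see \cite[Section 2]{PS} or \cite{La})
\[
\partial_tV^\eta=\py\big((c-v_1)V^\eta-K(\eta)\chi\big),\qquad
\partial_t\chi=\py\big((c-v_1)\chi-\mathfrak aV^\eta\big).
\]
Here $\mathfrak a=1-(c-v_1)v_2'$ is minus the vertical derivative of the pressure at the surface. It is positive by Hopf's lemma, since the pressure is superharmonic.

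Let $y=X(\xi)$ be the inverse of $\xi=y-c^{-1}\int_0^yu$. It is the trace of a conformal map from the flat strip, $X(\xi)-\xi$ is bounded, and $(K(\eta)\chi)\circ X=K_0(X'\,\chi\circ X)$. For $f=X'\,(V^\eta,\chi)\circ X$, the operator $L$ becomes
\begin{equation}\label{conf}
f\mapsto\partial_\xi\big(vf_1-K_0f_2,\ vf_2-\mathfrak bf_1\big),\qquad v=\frac{(c-v_1)\circ X}{X'},\qquad\mathfrak b=\frac{\mathfrak a\circ X}{X'} .
\end{equation}
The coefficients $v$ and $\mathfrak b$ are positive, and converge exponentially to $c$ and $1$, together with their derivatives. We study \eqref{conf} on $\mathcal Z=e^{-a\xi}(L^2\times H^{-1/2})$, with domain $e^{-a\xi}(H^1\times H^{1/2})$. The norm of $f$ in $\mathcal Z$ lies between multiples of $\|V\|_{-1,a}$ and $\|V\|_{1,a}$.

\smallskip
\emph{Fredholm property.} The function $\Omega(\xi)=\xi(\tanh\xi/\xi)^{1/2}$ satisfies $0<\Omega'\le1$ on $\RR$, and $\Omega'''$ is bounded in a strip. Hence $|\mathrm{Im}\,\Omega(\xi+ia)|\le a(1+Ca^2)$ for small $a\geq0$. So $\lambda-L_0$ is invertible on $\mathcal Z$ when $\re\lambda>-a(c-1-Ca^2)$. Its inverse is a multiplier with a holomorphic symbol, which gives the first assertion of (ii).

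The operator $v^{-1}(\lambda-L)-c^{-1}(\lambda-L_0)$ has order $\frac12$ and decaying coefficients, so it is relatively compact. Thus $\lambda-L$ is Fredholm of index zero in the same half-plane. Moreover, $L$ is $v\partial_\xi$ plus an operator of order $\frac12$. Hence its resolvent preserves $\cH_a$, and the domain of $L^s$ is $e^{-a\xi}(H^s\times H^{s-1/2})$.

\smallskip
\emph{Large $|\lambda|$.} Let $J=(1-\partial_\xi^2)^{1/4}$ and $p=(\sqrt{\mathfrak b}\,e^{a\xi}f_1,\ J^{-1}(e^{a\xi}f_2))\in L^2$. In this variable, $L$ equals
\[
v\partial_\xi-av+\begin{pmatrix}\beta_1&0\\0&\beta_2\end{pmatrix}
-\begin{pmatrix}0&\sqrt{\mathfrak b}\,\partial_\xi J^{-1}\\J^{-1}\partial_\xi\sqrt{\mathfrak b}&0\end{pmatrix}
\]
up to an operator of order $-\frac12$. The functions $\beta_i$ decay exponentially, and the last matrix is skew-adjoint of order $\frac12$. Choose a smooth increasing function $\omega$, bounded above and below by positive constants and with bounded derivatives, such that $(\omega v)'\ge2\omega(|\beta_1|+|\beta_2|)$. One can take $\omega'/\omega=C/\cosh(\varepsilon\xi)$. The commutator of $\omega$ with the last matrix has order $-\frac12$. With $v_0=\inf v$, we get
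\begin{equation}\label{diss}
\re(\omega Lp,p)_{L^2}\le-av_0(\omega p,p)_{L^2}+C\|p\|_{L^2}\|p\|_{H^{-1/2}} .
\end{equation}
If $(\lambda-L)p=r$, then $|\lambda|\|p\|_{H^{-1}}\le C\|p\|_{L^2}+\|r\|_{L^2}$. By interpolation,
\[
\|p\|_{H^{-1/2}}\le C|\lambda|^{-1/2}(\|p\|_{L^2}+\|r\|_{L^2}).
\]
With \eqref{diss}, this gives $\|p\|_{L^2}\le C_\varepsilon\|r\|_{L^2}$ for $\re\lambda\ge-av_0+\varepsilon$ and $|\lambda|$ large. The analytic Fredholm theorem now proves (i), with $\mu_a=a\min(v_0,\frac{c-1}2)$.

\smallskip
\emph{Proof of {\rm(ii)} and {\rm(iii)}.} An eigenfunction with $\re\lambda>0$ satisfies $V=-(\lambda-L_0)^{-1}\py F'(R)V$. By \eqref{loc}, it belongs to $\cH_a$ for every $a\in[0,a_0]$. So these eigenvalues do not depend on $a$, and (i) with $a>0$ shows that they are finite in number.

By \eqref{diss} and the Lumer--Phillips theorem, $L$ generates a semigroup on $\mathcal Z$. For a strictly stable wave, the resolvent on the range of $1-\Pi$ is bounded in a half-plane $\re\lambda\ge-2\mu$ with $\mu>0$. The Gearhart--Pr\"uss theorem \cite{Pr} gives exponential decay in $\mathcal Z$, and therefore in the domain of $L^5$. This implies (iii).

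\smallskip
\emph{Proof of {\rm(iv)}.} By \eqref{conf}, elements of the kernel correspond to decaying solutions $g=vf_1$ of
\[
g=K_0(\mathfrak pg),\qquad\mathfrak p=\mathfrak b/v^2>0,
\]
with the same parity. The convolution kernel of $K_0$ is $\frac1\pi\ln\coth\frac{\pi|\xi|}4$, which is even and strictly decreasing in $|\xi|$. On odd functions, $K_0$ therefore acts on $(0,\infty)$ as a symmetric operator $K_+$ with positive kernel. The solution $g_0$ coming from $-R'$ is positive on $(0,\infty)$.

For any real odd solution $g$, we have $|g|\le K_+(\mathfrak p|g|)$. Both sides have the same integral against $\mathfrak pg_0$. So equality holds, and $g$ does not change sign on $(0,\infty)$. Applying this to $g-\theta g_0$, with $\theta$ chosen so that its integral against $\mathfrak pg_0$ is zero, we find $g=\theta g_0$. \qed

\section{Monotonicity and modulation arguments}

\subsection{Proof of Proposition \ref{pr:space}}

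Let $f=-\phi_t$. This function is harmonic, satisfies $f_z=0$ at the bottom, and equals $\eta+\frac12|\nabla\phi|^2$ on the surface. The local conservation of energy reads
\[
\partial_t\cE+\partial_x\mathcal J=0,\qquad\mathcal J=\int_{-1}^\eta f\phi_x\,dz .
\]
Let $\varphi(x)=e^{\alpha x}/(1+e^{\alpha x})$. We have $\frac12\alpha^2<\frac13\kappa_2^2<1-\kappa_2\cot\kappa_2=1-c_2^{-2}$. So we can fix $c'$ and $c_0$ with
\[
(1-\tfrac12\alpha^2)^{-1/2}<c'<c_0<c_2 .
\]

\begin{lemma}[Flux inequality]\label{le:flux}
There is $\varepsilon>0$ with the following property. Let $U$ vary in a set as in Lemma \ref{le:W}, and suppose that $\eta$, $\eta_x$, $\eta_{xx}$, $\nabla\phi$ and $\nabla^2\phi$ are bounded by $\varepsilon$ for $x\ge X$. Then, for all $\xi\in\RR$,
\[
\int\varphi'(x-\xi)|\mathcal J|\,dx\le c_0\int\varphi'(x-\xi)\,\cE\,dx+Ce^{\alpha(X-\xi)} .
\]
\end{lemma}

\begin{proof}
Let $\omega=\varphi'(\cdot-\xi)$, so that $|\omega'|\le\alpha\omega$ and $|\omega''|\le\alpha^2\omega$. Let $d=1+\eta$ and
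\[
\Theta=\tfrac12\,\omega(x)\big(d^2-(1+z)^2\big)\ge0 .
\]
This function vanishes on the surface, and $\Theta_z=0$ at the bottom. Since $f^2$ is subharmonic, Green's formula gives
\[
\iint f^2(-\Delta\Theta)\le\int\omega\,d\,(1+d_x^2)\,f^2|_{z=\eta}\,dx ,
\]
where
\[
-\Delta\Theta=\omega-\tfrac12\omega''\big(d^2-(1+z)^2\big)-2\omega'dd_x-\omega(dd_x)_x .
\]
All the functions involved are bounded. So the region $x<X$ contributes at most $C\int_{x<X}\omega\le Ce^{\alpha(X-\xi)}$ to each integral.

For $x\ge X$, we have $-\Delta\Theta\ge(1-\frac12\alpha^2-C\varepsilon)\omega$. Integrating $\partial_z|\nabla\phi|^4$ in $z$, we also have $|\nabla\phi|^4|_{z=\eta}\le C\varepsilon^2\int|\nabla\phi|^2dz$. Hence
\[
f^2|_{z=\eta}\le(1+\varepsilon)\eta^2+C\varepsilon\int|\nabla\phi|^2dz .
\]
For $\varepsilon$ small, it follows that
\[
\iint\omega f^2\le c'^2\int\omega\eta^2+C\varepsilon\iint\omega|\nabla\phi|^2+Ce^{\alpha(X-\xi)} .
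\]
We conclude with $|f\phi_x|\le\frac1{2c'}f^2+\frac{c'}2|\nabla\phi|^2$.
\end{proof}

In case (i), let $\bar c=c_2$ and $I=(-\infty,T]$. In case (ii), let $\bar c=c_1$ and $I=[T,\infty)$. There is $X_0$ such that the hypothesis of Lemma \ref{le:flux} holds with $X=\bar ct+X_0$ for all $t\in I$. For large $|t|$, this follows from the convergence to a sum of solitary waves and the weighted elliptic estimates of Appendix A.1. On bounded time intervals it follows from compactness.

Let $t_0<t_1$ in $I$, $r>0$ and $\xi(t)=\bar ct_1+r+c_0(t-t_1)$. Then
\[
\frac d{dt}\int\varphi(x-\xi(t))\,\cE\,dx\le Ce^{-\alpha r}e^{-\alpha(\bar c-c_0)(t_1-t)} ,
\]
and so
\begin{equation}\label{mono}
\int\varphi(x-\bar ct_1-r)\,\cE(t_1)\,dx\le\int\varphi(x-\xi(t_0))\,\cE(t_0)\,dx+Ce^{-\alpha r}.
\end{equation}
In case (i), the integral on the right tends to $0$ as $t_0\to-\infty$, because $\xi(t_0)-c_2t_0\to+\infty$. In case (ii), we take $t_0=T$, and this integral is at most $Ce^{-\alpha r}$ by \eqref{hyp}. We multiply \eqref{mono} by $e^{\alpha r}$ and let $r\to\infty$. In both cases,
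\[
\sup_{t\in I}\int e^{\alpha(x-\bar ct)}\cE\,dx<\infty .
\]
This proves (i). In case (ii), applying (i) to $U(-t,-x)$ shows that $\int e^{-\alpha(x-c_2t)}\cE\,dx$ is bounded as well. All Sobolev norms of $\eta$ and $\nabla\phi$ are bounded. By interpolation and the trace theorem, $U$ is bounded in $\cH_b^{(1)}$ and $\cH_{-b}^{(2)}$ for $0\le b<\frac\alpha2$. The same is true of $\tR_1$ and $\tR_2$, and $a_1<\frac\alpha2$. \qed

\subsection{Proof of Proposition \ref{pr:time}}

Fix $j$ and write $R=R_j$, $c=c_j$, $L=L_j$. Let $a\in(0,a_1/2)$ be small. Set $b=a$ if $j=1$ and $b=-a$ if $j=2$. On $\cH_b$, write the spectral projection at $0$ as
\[
\Pi V=\pi_1(V)R'+\pi_2(V)Y,\qquad LY=-R'.
\]
Then $\pi_1L=-\pi_2$ and $\pi_2L=0$. The range of $L$ has codimension one and is annihilated by $\langle R,\cdot\rangle$, so $\pi_2$ is a multiple of this form.

By Proposition \ref{pr:space}(ii) and \eqref{interp}, $w\to0$ in $\cH_b^{(j)}$. For large $t$, the implicit function theorem gives a $C^1$ function $\xi(t)$ such that $\xi-x_j\to0$ and $v=U(t,\cdot+\xi(t))-R$ satisfies $\pi_1(v)=0$. Then $v\to0$ in $\cH_b$, and
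\[
\partial_tv=Lv+(\dot\xi-c)R'+g,\qquad g=(\dot\xi-c)\py v-\py N,
\]
where $N=\cF(R+v)-\cF(R)-\cF'(R)v$.

Fix $\mu>0$ small, and set $n=\|v\|_{4,b}+e^{-\mu t}$ and $\beta=\pi_2(v)$. The function $v$ is the sum of a term tending to $0$ in $\cH_0$ and of the other solitary wave, which is exponentially small in $\cH_b$ and $\cH_{b/2}$. By Lemma \ref{le:W} and the second inequality in \eqref{interp},
\[
\|N\|_{7,b}\le C\|v\|_{9,b/2}^2=o(n),\qquad\|N\|_{1,2b}\le Cn^2 .
\]
Applying $\pi_1$ and $\pi_2$ to the equation, we get
\begin{equation}\label{mod}
\dot\xi-c=\beta+o(n),\qquad|\dot\beta|\le Cn^2,\qquad\|g\|_{6,b}\le\varepsilon(t)\,n,
\end{equation}
where $\varepsilon$ is continuous and tends to $0$. We claim that there is a positive function $p$ such that, for large $t$,
\begin{equation}\label{p}
n\le C(|\beta|+p),\qquad\dot p\le-\mu p+o(n).
\end{equation}
For $j=1$, this follows from Duhamel's formula and Lemma \ref{le:L}(iii), with
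\[
p=e^{-\mu t}+\int_{T'}^te^{-\mu(t-t')}\varepsilon n\,dt'
\]
and $T'$ large. For $j=2$, we use Duhamel's formula from $+\infty$ and obtain
\[
n\le C(|\beta|+e^{-\mu t}+Q),\qquad Q=\int_t^\infty e^{-\mu(t'-t)}\varepsilon n\,dt' .
\]
At large times where $Q\ge|\beta|+e^{-\mu t}$, we have $\dot Q\ge\frac\mu2Q$ and $\dot\beta=o(Q)$. This inequality would therefore persist, and $Q$ would grow exponentially, which is impossible. So \eqref{p} holds with $p=e^{-\mu t}$.

By \eqref{mod} and \eqref{p}, if $|\beta|\ge p$ at some large time, then this remains true afterwards. In that case $|\dot\beta|\le C\beta^2$, so $\beta$ keeps its sign and $|\beta|\ge1/(Ct)$. Then $\dot\xi-c=\beta(1+o(1))$ contradicts $\xi-x_j\to0$. Thus $|\beta|<p$ for large $t$, and $\dot p\le-\frac\mu2p$. It follows that $n$ and $\xi-x_j$ decay exponentially. By interpolation, $w$ decays exponentially in $\cH_a^{(1)}$ and in $\cH_{-a}^{(2)}$.

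Finally, conservation of energy and \eqref{out} give $H(U)=H(R_1)+H(R_2)$. The difference
\[
H(\tR_1+\tR_2+w)-H(R_1)-H(R_2)-H(w)
\]
is a sum of integrals of $H''$ evaluated on the pairs $(\tR_1,\tR_2)$, $(\tR_1,w)$ and $(\tR_2,w)$. These are exponentially small, by Lemma \ref{le:W} and the bounds just proved. Hence $H(w)$ is exponentially small. For small $w$ we have $\|w\|_{H^{-1}}^2\le CH(w)$, and interpolation completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{AT} C. J. Amick and J. F. Toland, On solitary water-waves of finite amplitude, Arch. Rational Mech. Anal. 76 (1981).
\bibitem{Be} J. T. Beale, The existence of solitary water waves, Comm. Pure Appl. Math. 30 (1977).
\bibitem{BT} B. Buffoni and J. F. Toland, \emph{Analytic Theory of Global Bifurcation}, Princeton University Press, 2003.
\bibitem{CWW} R. M. Chen, S. Walsh and M. H. Wheeler, Existence and qualitative theory for stratified solitary water waves, Ann. Inst. H. Poincar\'e C 35 (2018).
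\bibitem{CGHHS} W. Craig, P. Guyenne, J. Hammack, D. Henderson and C. Sulem, Solitary water wave interactions, Phys. Fluids 18 (2006).
\bibitem{CS} W. Craig and P. Sternberg, Symmetry of solitary waves, Comm. Partial Differential Equations 13 (1988).
\bibitem{FH} K. O. Friedrichs and D. H. Hyers, The existence of solitary waves, Comm. Pure Appl. Math. 7 (1954).
\bibitem{La} D. Lannes, \emph{The Water Waves Problem}, American Mathematical Society, 2013.
\bibitem{Li} Z. Lin, On linear instability of 2D solitary water waves, Int. Math. Res. Not. (2009).
\bibitem{LH} M. S. Longuet-Higgins, On the mass, momentum, energy and circulation of a solitary wave, Proc. Roy. Soc. London A 337 (1974).
\bibitem{MM1} Y. Martel and F. Merle, Description of two soliton collision for the quartic gKdV equation, Ann. of Math. 174 (2011); arXiv:0709.2672.
\bibitem{MM2} Y. Martel and F. Merle, Inelastic interaction of nearly equal solitons for the quartic gKdV equation, Invent. Math. 183 (2011); arXiv:0910.3204.
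\bibitem{MM3} Y. Martel and F. Merle, On the nonexistence of pure multi-solitons for the quartic gKdV equation, Int. Math. Res. Not. (2015); arXiv:1409.7876.
\bibitem{MMM} Y. Martel, F. Merle and T. Mizumachi, Description of the inelastic collision of two solitary waves for the BBM equation, Arch. Rational Mech. Anal. 196 (2010).
\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov, Multi-solitons and related solutions for the water-waves system, SIAM J. Math. Anal. 47 (2015).
\bibitem{Mu} C. Mu\~noz, On the inelastic two-soliton collision for gKdV equations with general nonlinearity, Int. Math. Res. Not. (2010).
\bibitem{PS} R. L. Pego and S.-M. Sun, Asymptotic linear stability of solitary water waves, Arch. Rational Mech. Anal. 222 (2016); theorem numbers refer to arXiv:1009.0494.
\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, Comm. Math. Phys. 164 (1994).
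\bibitem{Pe} G. Perelman, Two soliton collision for nonlinear Schr\"odinger equations in dimension 1, Ann. Inst. H. Poincar\'e C 28 (2011).
\bibitem{Pr} J. Pr\"uss, On the spectrum of $C_0$-semigroups, Trans. Amer. Math. Soc. 284 (1984).
\bibitem{SW} G. Schneider and C. E. Wayne, The long-wave limit for the water wave problem I, Comm. Pure Appl. Math. 53 (2000).
\bibitem{St} V. P. Starr, Momentum and energy integrals for gravity waves of finite height, J. Marine Res. 6 (1947).
\bibitem{Ta} M. Tanaka, The stability of solitary waves, Phys. Fluids 29 (1986).
\bibitem{WM} P. D. Weidman and T. Maxworthy, Experiments on strong interactions between solitary waves, J. Fluid Mech. 85 (1978).
\bibitem{Wi} J. Wilkening, Relative-periodic elastic collisions of water waves, arXiv:1405.2139.
\bibitem{ZS} Q. Zou and C. H. Su, Overtaking collision between two solitary waves, Phys. Fluids 29 (1986).
\end{thebibliography}

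\end{document}
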